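\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\RCD}{\operatorname{RCD}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
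\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Unique continuation and critical sets\\ under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the dimensions in which a lower Ricci curvature bound forces unique continuation on noncollapsed spaces. On a noncollapsed $\RCD(K,3)$ space, a harmonic function or eigenfunction which vanishes on an open set vanishes identically. In fact, strong unique continuation holds at every regular point outside a fixed set of Hausdorff dimension at most one. In the absence of boundary, the critical set of a nonconstant harmonic function has dimension at most one, as in $\R^3$. These statements fail in dimension four, and hence in every dimension $n\geq 4$, even for uniform limits of smooth metrics which are bi-Lipschitz close to a flat metric and have almost nonnegative Ricci curvature.
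\end{abstract}

{\small\tableofcontents}

\section{Introduction}

This paper concerns the zeros and critical points of weak solutions of
\begin{equation}\label{eq}
\Delta u=Vu\,,\qquad |V|\leq\lambda\,,
\end{equation}
when the only available curvature information is a lower Ricci bound. The main examples are harmonic functions and eigenfunctions. We work on the noncollapsed $\RCD(K,n)$ spaces of \cite{DPG}, that is, on $\RCD(K,n)$ spaces whose reference measure is $\cH^n$. This class contains the Gromov--Hausdorff limits of complete $n$-manifolds with $\Ric\geq K$ and $\Vol(B_1(p))\geq v>0$. Solutions of \eqref{eq} are locally Lipschitz, and we define the critical set by
\begin{equation}
\cC(u)\equiv\Big\{x:\ \liminf_{r\to0}\ r^{-1}\sup_{B_r(x)}|u-u(x)|=0\Big\}\,.
\end{equation}
We first describe the background and the results informally. Precise statements are in Sections \ref{ss:three} and \ref{ss:four}.

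\paragraph{Lipschitz coefficients} For a Lipschitz metric, unique continuation follows from the almost monotonicity of the frequency \cite{GL}. Cheeger, Naber and Valtorta \cite{CNV} used the frequency to show that the $r$-neighborhood of the critical set has volume at most $C_\eta r^{2-\eta}$. The loss $\eta$ was removed in \cite{NV}, and for Euclidean harmonic functions the sharp bound on $\cH^{n-2}(\cC(u))$ is proved in \cite{FGJW}. For H\"older coefficients, Pli\'s \cite{Pl} and Miller \cite{Mi} constructed solutions in dimension three which vanish on an open set. Accordingly, the estimates of \cite{HJ} for such coefficients assume a doubling condition.

\paragraph{Lower Ricci bounds} On a manifold, the constants in \cite{CNV} depend on the sectional curvature. With only a lower Ricci bound, it was not known whether the critical set on a limit space can have interior points. This is the weak unique continuation problem for $\RCD$ spaces, described as long-standing in \cite{DZ1} and in \cite[Open question 4.14]{Vi}. Deng and Zhao \cite{DZ1,DZ2} proved weak unique continuation on $\RCD(K,2)$ spaces. They also constructed collapsed $\RCD(K,4)$ spaces on which a solution vanishes to infinite order at one point. For noncollapsed limits with two-sided Ricci bounds the regular set is a $C^{1,\alpha}$ manifold, and the classical theory applies; see \cite{HoL}.

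We solve the problem for noncollapsed spaces: \emph{weak unique continuation holds on all noncollapsed $\RCD(K,n)$ spaces, for all $K$, if and only if $n\leq3$.}

\paragraph{Why dimension three} In harmonic coordinates, Bochner's inequality shows that the Laplacian of the inverse metric $a^{ij}$ is dominated by a finite measure $\mu$. So the Christoffel symbols are bounded by the potential $\mu*|x|^{1-n}$, which can be infinite on a dense set. A Carleman estimate requires a weight whose Hessian has positive trace on the $2$-planes containing its gradient. The most singular radial function whose Hessian has nonnegative trace on all $2$-planes is $\log|x|$ (see \cite{HL}), and its Hessian has size $|x|^{-2}$. The two kernels agree exactly when $n=3$. In that case we can add a potential of $\mu$ to the weight and dominate the Christoffel symbols, with a logarithmic loss.

Because of this loss, a ball on which $\mu$ has normalized mass $\eps$ satisfies a three ball inequality only for frequencies up to $\exp(c/\sqrt\eps)$. A short piece of a typical geodesic is covered by a small multiple of $1/\sqrt\eps$ such balls, and each of them costs a constant factor in the frequency. This is just enough.

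In dimension four, positive Ricci curvature can be concentrated near a Cantor set so efficiently that it pays for a Pli\'s type oscillation of the metric there. The oscillation turns out not to be needed anywhere else.

\paragraph{Sources of the methods} The commutator argument in Lemma \ref{l:carleman} is the classical one \cite{Ho}. Adapting a Carleman weight to the data goes back to Wolff \cite{Wo} and Koch--Tataru \cite{KT}. The truncated Newtonian kernel in Lemma \ref{l:flat} is that of Sawyer \cite{Sa}, whose theorem on Kato class potentials also singles out dimension three. The dimension count in Section \ref{ss:crit} is the cone-splitting argument of \cite{Han,CNV}.

In Section \ref{s:four} we prescribe the logarithmic size of a solution, realize it by a random sum of complex WKB packets (as in \cite{Ho,DSZ}), and absorb the error into the metric. This scheme, including the Hessian condition on the logarithmic size and the use of corrugations, appears in the counterexamples \cite{OAI} to Yau's nodal conjecture. The new ingredient in that section is Proposition \ref{p:pattern}.

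\subsection{The Main Theorems in Dimension Three}\label{ss:three}

Let $\cR\subseteq X$ be the regular set, consisting of the points whose tangent cones are Euclidean. We write $\dim$ for Hausdorff dimension. We say that $u$ vanishes to infinite order at $x$ if $\sup_{B_r(x)}|u|=O(r^N)$ for every $N$.

\begin{theorem}\label{t:ucp}
Let $X$ be a noncollapsed $\RCD(K,3)$ space. There is a set $E\subset\cR$ with $\dim E\leq1$ and the following property. If $u$ solves \eqref{eq} on a connected open set $\Omega\subseteq X$ and vanishes to infinite order at a point of $(\Omega\cap\cR)\setminus E$, then $u\equiv0$. In particular, if $u$ vanishes on a nonempty open subset of $\Omega$, then $u\equiv0$.
\end{theorem}

\begin{theorem}\label{t:crit}
Let $X$ and $\Omega$ be as above, and let $u\not\equiv0$ solve \eqref{eq} on $\Omega$. Then
\begin{enumerate}
\item $\dim u^{-1}(0)\leq2$ and $\dim\big(\cC(u)\cap u^{-1}(0)\cap\cR\big)\leq1$.
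\item If $u$ is harmonic and nonconstant, then $\dim(\cC(u)\cap\cR)\leq1$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $X$ has no boundary, for instance if it is a noncollapsed limit of complete manifolds, then $\dim(X\setminus\cR)\leq1$. The intersection with $\cR$ can then be dropped. Polynomials on $\R^3$ show that the bounds are optimal. Weak unique continuation for $n\leq2$ follows by taking products with Euclidean factors.
\end{remark}

By compactness we obtain a uniform statement on smooth manifolds.

\begin{corollary}\label{c:smooth}
For all $v,\Lambda,\eta>0$ there is $\delta>0$ with the following property. Let $M^3$ be complete, with $\Ric\geq-2$ and $\Vol(B_1(p))\geq v$. If $u$ is harmonic on $B_2(p)$, with $\int_{B_1(p)}|\nabla u|^2\geq1$ and $\int_{B_2(p)}|\nabla u|^2\leq\Lambda$, then
\[
\Vol\big(\{|\nabla u|<\delta\}\cap B_1(p)\big)<\eta\,.
\]
\end{corollary}

\begin{remark}
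We do not obtain the Minkowski estimate of \cite{CNV} under these hypotheses. We also make no claim about the order of vanishing at points of $E$, or about collapsed spaces.
\end{remark}

\subsection{The Counterexample in Dimension Four}\label{ss:four}

Let $\T=\R/2\Z$, and let $g_0=dt^2+dz^2$ be the flat metric on $\R\times\T^{n-1}$.

\begin{theorem}\label{t:counter}
Let $n\geq4$ and $\eta>0$. There are smooth metrics $g_j$ on $\R\times\T^{n-1}$, with
\[
\Ric_{g_j}\geq-\eta\,,\qquad |g_j-g_0|\leq\eta\,,
\]
which converge uniformly to a continuous metric $g_\infty$ with the following property. For some $t_1>0$ there is a $g_\infty$-harmonic function $u\in C^1(\{t<t_1\})$ which vanishes on $\{t\leq0\}$, but does not vanish identically near any point of $\{t=0\}$.
\end{theorem}

\begin{remark}
The limit is a noncollapsed Ricci limit space all of whose points are regular. On a slab around $\{t=0\}$, the $g_j$-harmonic functions with the boundary values of $u$ converge to $u$ in $W^{1,2}$. After a fixed rescaling, this shows that Corollary \ref{c:smooth} is false for every $n\geq4$.
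\end{remark}

Sections \ref{s:charts}--\ref{s:ucp} treat dimension three. Section \ref{s:four} proves Theorem \ref{t:counter} and is independent of them.

\section{Harmonic charts}\label{s:charts}

In Sections \ref{s:charts}--\ref{s:ucp}, $X$ is a noncollapsed $\RCD(-\kappa,3)$ space with $\kappa>0$, and $\m=\cH^3$. Metric balls are written $B_r(x)$, and $f_{x,r}$ is the average of $f$ on $B_r(x)$. Euclidean balls are written $D_r(y)$, with $D_r=D_r(0)$. The symbol $\partial$ denotes Euclidean derivatives, and $\Xi_\rho$ is a standard radial mollifier supported in $D_\rho$.

\subsection{Standard Facts}

For a harmonic map $b=(b^1,b^2,b^3)$ we put
\[
a^{ij}=\langle\nabla b^i,\nabla b^j\rangle\,,\qquad J=\sqrt{\det a}\,.
\]
We use the following known results.

\begin{enumerate}
\item[(F1)] We have $\dim(X\setminus\cR)\leq2$, and $\dim(X\setminus\cR)\leq1$ if $X$ has no boundary \cite{CC,DPG}. Almost every pair of points is joined by a minimizing geodesic contained in $\cR$ \cite{CN,De}.

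\item[(F2)] $X$ is locally doubling and satisfies a local Poincar\'e inequality. Given $x$, almost every $y$ is joined to $x$ by a unique geodesic $\gamma_y:[0,1]\to X$ starting at $x$. If $\kappa s^2\leq1$, then $y\mapsto\gamma_y(t)$ pushes $\m|_{B_s(x)}$ forward to a measure bounded by $Ct^{-3}\m$ \cite{GRS}.

\item[(F3)] If $u$ solves \eqref{eq} on $B_{2r}(x)$ and $(\kappa+\lambda)r^2\leq1$, then $|u|+r|\nabla u|\leq C(\fint_{B_{2r}(x)}u^2)^{1/2}$ on $B_r(x)$ \cite{Ji}. Where $\m(B_s)\simeq s^3$, the Dirichlet Green function of a ball satisfies $0\leq G(y,z)\leq C/d(y,z)$ \cite{BM}.

\item[(F4)] If $f$ is harmonic, then $|\nabla f|^2\in W^{1,2}_{loc}$ and $|\nabla|\nabla f|^2|\leq2|\nabla^2f||\nabla f|$. The distributional Laplacian $\bD|\nabla f|^2$ is a Radon measure, and $\bD|\nabla f|^2\geq2(|\nabla^2f|^2-\kappa|\nabla f|^2)\m$ \cite{Gi}.

\item[(F5)] For each $\eta>0$ there is $\delta>0$ with the following property. Suppose that $\kappa r^2\leq\delta$, that $b:B_{10r}(x)\to\R^3$ is harmonic, and that $\fint_{B_{10r}(x)}|a-I|\leq\delta$. Then $b$ maps $B_r(x)$ homeomorphically onto an open set containing $D_{(1-\eta)r}(b(x))$. Moreover, for $y,z\in B_r(x)$ and $s\leq r$,
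\[
(1-\eta)r^{-\eta}d(y,z)^{1+\eta}\leq|b(y)-b(z)|\leq(1+\eta)d(y,z)\,,\qquad \m(B_s(y))\simeq s^3\,.
\]
At a regular point such maps exist for all small $r$. This is the canonical Reifenberg theorem of \cite{CJN}; for $\RCD$ spaces see \cite{BNS,HP,KM}.
\end{enumerate}

In the situation of (F5) we identify $B_r(x)$ with its image. For $\phi\in C_c^\infty(b(B_r(x)))$, the area formula \cite{AK}, the harmonicity of $b$ and the chain rule give
\begin{equation}\label{e:ident}
\int\phi\,J\,d\m=\int\phi\,dy\,,\qquad \int a^{ij}\partial_j\phi\,d\m=0\,,\qquad \Delta\phi=a^{ij}\partial_{ij}\phi\,.
\end{equation}

\subsection{The Curvature Measure and its Almost Monotonicity}

Define
\[
\bmu=\bD a+\kappa(2a+I)\,\m\,,\qquad \mu=\tr\bmu\,.
\]
Applying (F4) to linear combinations of the $b^i$ shows that the matrix valued measure $\bmu$ is nonnegative, and that
\begin{equation}\label{e:mu}
\kappa\m+|\bD a|+|\nabla a|^2\m\leq C\mu\,,
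\end{equation}
where $C$ depends only on the Lipschitz constant of $b$. On the domain of a chart, the Poincar\'e inequality then gives
\begin{equation}\label{e:poincare}
\fint_{B_r(x)}|a-a_{x,r}|^2\leq C\,\frac{\mu(B_r(x))}{r}\,.
\end{equation}

\begin{definition}
A harmonic map $b:B_{200r}(p)\to\R^3$ with $b(p)=0$ is an \emph{$\eps$-chart at $(p,r)$} if
\[
\kappa r^2\leq\eps\,,\qquad \fint_{B_{200r}(p)}|a-I|^2\leq\eps\,,\qquad \mu(B_{200r}(p))\leq\eps r\,.
\]
\end{definition}

This notion is scale invariant. In the rest of the section $b$ is an $\eps$-chart at $(p,1)$, with $\eps$ so small that (F5) holds on $B_{20}(p)$ with $\eta=1/100$. The constants $C$ are absolute. We first improve \eqref{e:poincare} to a bound on the oscillation which is linear in $\mu$.

\begin{lemma}\label{l:osc}
For $x\in B_{10}(p)$ and $r\leq1$,
\[
\Big(\fint_{B_r(x)}|a-a_{x,r}|^2\Big)^{1/2}\leq Cr\Big(\sqrt\eps+\int_{B_4(x)}\frac{d\mu(y)}{(r+d(x,y))^2}\Big)\,.
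\]
\end{lemma}

\begin{proof}
Let $G$ be the Green function of $B_4(x)$. Then $h=a+\int G(\cdot,y)\,d\bD a(y)$ is harmonic. Since $\|G(\cdot,y)\|_{L^2}\leq C$, we have $\|h-I\|_{L^2}\leq C\sqrt\eps$. By (F3), $h$ oscillates by at most $Cr\sqrt\eps$ on $B_r(x)$.

If $d=d(x,y)\leq4r$, then $(\fint_{B_r(x)}G(\cdot,y)^2)^{1/2}\leq C/r$. If $d>4r$, then $G(\cdot,y)$ is harmonic and at most $C/d$ on $B_{d/2}(x)$, so by (F3) it oscillates by at most $Cr/d^2$ on $B_r(x)$. Now integrate in $y$, using Minkowski's inequality and \eqref{e:mu}.
\end{proof}

The next result says that the chart condition persists down to exponentially small scales. The proof is a monotonicity formula derived from an approximate contracted Bianchi identity.

\begin{proposition}\label{p:persist}
There is an absolute constant $c_0>0$ such that, if $\eps\leq c_0^2$, $x\in B_{10}(p)$ and $\exp(-c_0/\sqrt\eps)\leq r\leq1/10$, then
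\begin{equation}\label{e:persist}
\mu(B_r(x))\leq C\eps r\,,\qquad \fint_{B_r(x)}|a-I|^2\leq C\eps\,,\qquad D_{r/2}(x)\subseteq B_r(x)\subseteq D_{2r}(x)\,.
\end{equation}
\end{proposition}

\begin{proof}
Fix $x$. We prove $\mu(B_r(x))\leq C_0\eps r$ by descending induction on the scale. Here $C_0\geq100$ is chosen below, $c_0\leq1/C_0$, and the constants $C$ do not depend on $C_0$. The bound is clear for $1/100\leq r\leq4$. Suppose it holds for $r\geq2s$, where $s\geq\exp(-c_0/\sqrt\eps)$. Then it holds with $2C_0$ for $r\geq s$, and Lemma \ref{l:osc} gives
\begin{equation}\label{e:osc2}
\Big(\fint_{B_r(x)}|a-a_{x,r}|^2\Big)^{1/2}\leq C(r\sqrt\eps+C_0\eps)\,,\qquad s\leq r\leq1\,.
\end{equation}
Summing over dyadic radii, we get $|a_{x,r}-I|\leq C\sqrt\eps+CC_0\eps\log(2/r)\leq C\sqrt\eps$. This proves the second assertion of \eqref{e:persist} for $r\geq s$. The third follows from (F5) if $c_0$ is small.

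Let $s\leq r\leq1/100$. Put $(c^{ij})=a_{x,6r}$, let $(c_{ij})$ be its inverse, and put $q=a-c$. Since $a$ is bounded and $c$ is close to $I$,
\[
J=\sqrt{\det(c^{ij})}\,\Big(1+\tfrac12c_{ij}q^{ij}+O(|q|^2)\Big)\,.
\]
Let $\phi_1,\phi_2,\phi_3\in C_c^\infty(D_{3r}(x))$. By \eqref{e:ident}, both $\int a^{ij}\partial_j\phi_i\,d\m$ and $\int c^{ij}\partial_j\phi_i\,J\,d\m$ vanish. Hence
\[
\int q^{ij}\big(\partial_j\phi_i-\tfrac12c_{ij}c^{kl}\partial_l\phi_k\big)\,d\m=O\Big(\int|q|^2|\partial\phi|\,d\m\Big)\,.
\]
Also by \eqref{e:ident}, for $f\in C_c^\infty(D_{3r}(x))$ we have
\[
\int f\,d\bD a^{ij}=\int q^{ij}c^{kl}\partial_{kl}f\,d\m+O\Big(\int|q|^2|\partial^2f|\,d\m\Big)\,.
\]
Taking $\phi_i=c^{kl}\partial_{kl}Y_i$ for a vector field $Y$ supported in $D_{3r}(x)$, we obtain
\begin{equation}\label{e:bianchi}
\int\big(\partial_jY_i-\tfrac12c_{ij}c^{kl}\partial_lY_k\big)\,d\bD a^{ij}=O\Big(\int|q|^2|\partial^3Y|\,d\m\Big)\,.
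\end{equation}

Center the coordinates at $x$. Let $\psi$ be smooth and nonincreasing, equal to $1$ on $[0,2]$ and supported in $[0,3)$. Take $Y=\psi(\varrho)y$ with $\varrho=|y|/r$. In \eqref{e:bianchi}, replacing $c$ by $I$ costs $C\sqrt\eps\,\mu(B_{6r}(x))$, and replacing $\bD a$ by $\bmu$ costs $C\kappa r^3$. Using \eqref{e:osc2} and $C_0\sqrt\eps\leq1$, we find
\[
\Big|\int\Big(-\tfrac12(\psi+\varrho\psi')\delta_{ij}+\varrho\psi'\frac{y_iy_j}{|y|^2}\Big)d\bmu^{ij}\Big|\leq Cr\big(C_0\eps^{3/2}+\eps r^2\big)\,.
\]
The function $\Theta(r)=r^{-1}\int\psi(|y|/r)\,d\mu$ satisfies $r^2\Theta'=-\int(\psi+\varrho\psi')\,d\mu$. Since $\psi'\leq0$ and $\bmu\geq0$, it follows that
\[
r\Theta'(r)\geq-C\big(C_0\eps^{3/2}+\eps r^2\big)\,.
\]
Integrating from $r$ to $1/100$ gives
\[
r^{-1}\mu(B_r(x))\leq\Theta(r)\leq C\eps+CC_0\eps^{3/2}\log(1/r)\leq C\eps(1+c_0C_0)\leq2C\eps\,.
\]
The choice $C_0=\max\{100,2C\}$ closes the induction.
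\end{proof}

\section{The three ball inequality}\label{s:three}

The goal of this section is the following estimate.

\begin{theorem}\label{t:three}
For each $\eta\in(0,1]$ there are $c,\tau_0>0$ with the following property. Let $b$ be an $\eps$-chart at $(p,r)$, and let $u$ solve \eqref{eq} on $B_{20r}(p)$ with $\lambda r^2\leq1$. Put $M(s)=\sup_{\{|b|\leq s\}}|u|$. If $\tau_0\leq\tau\leq\exp(c/\sqrt\eps)$, then
\begin{equation}\label{e:three}
M(2r)\leq\max\big\{e^{(1+\eta)\tau}M(r),\ e^{-\tau}M(4r)\big\}\,.
\end{equation}
\end{theorem}

\subsection{A Carleman Estimate with Variable Convexity}

\begin{lemma}\label{l:carleman}
There are absolute constants $\delta,C>0$ with the following property. Let $\tau>0$, and let $\varphi$ and $W>0$ be smooth functions on a smooth Riemannian $3$-manifold. Put $H=\nabla^2\varphi$ and $\nu=\nabla\varphi/|\nabla\varphi|$. Assume that $10^{-2}\leq|\nabla\varphi|\leq10^2$, and that
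\begin{gather}
H(\nu,\nu)+H(e,e)\geq2W\quad\text{for every unit vector }e\perp\nu\,,\label{e:pc}\\
|H|^2+|\nabla H|+|\nabla W|\leq\delta\tau W\,.\label{e:slow}
\end{gather}
Then $\tau^3\int We^{2\tau\varphi}f^2\leq C\int e^{2\tau\varphi}|\Delta f|^2$ for all $f\in C_c^\infty$.
\end{lemma}

\begin{proof}
Put $v=e^{\tau\varphi}f$. Then $e^{\tau\varphi}\Delta f=Sv+Tv$, where $S=\Delta+\tau^2|\nabla\varphi|^2$ and $T=-2\tau\nabla\varphi\cdot\nabla-\tau\Delta\varphi$. Integration by parts gives
\[
2\int Sv\,Tv=\int4\tau H(\nabla v,\nabla v)+4\tau^3H(\nabla\varphi,\nabla\varphi)v^2+2\tau v\,\nabla v\cdot\nabla\Delta\varphi\,.
\]
Let $k=H(\nu,\nu)-W$. Since $\int\tau^2k|\nabla\varphi|^2v^2=\int k|\nabla v|^2+kvSv+v\nabla v\cdot\nabla k$, the right side equals
\begin{equation}\label{e:comm}
\int4\tau\big(H(\nabla v,\nabla v)+k|\nabla v|^2\big)+4\tau^3W|\nabla\varphi|^2v^2+4\tau kvSv+\tau v\,\nabla v\cdot\nabla(4k+2\Delta\varphi)\,.
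\end{equation}
Note that $W\leq|H|$. Split $\nabla v$ into its parts along and orthogonal to $\nu$. By \eqref{e:pc}, Young's inequality and \eqref{e:slow},
\[
H(\nabla v,\nabla v)+k|\nabla v|^2\geq\tfrac12W|\nabla v|^2-C\frac{|H|^2}{W}(\partial_\nu v)^2\geq\tfrac12W|\nabla v|^2-C\delta\tau(\partial_\nu v)^2\,.
\]
Again by \eqref{e:slow}, we have $|\nabla(4k+2\Delta\varphi)|\leq C\delta\tau W$ and
\[
\tau^2(\partial_\nu v)^2\leq C|Tv|^2+C\delta\tau^3Wv^2\,,\qquad |4\tau kvSv|\leq|Sv|^2+C\delta\tau^3Wv^2\,.
\]
Add $\int|Sv|^2+|Tv|^2$ to \eqref{e:comm}. For small $\delta$ all the error terms are absorbed, and we obtain $\int|Sv+Tv|^2\geq\tau^3\int W|\nabla\varphi|^2v^2$.
\end{proof}

\subsection{The Weight}

Rescale so that $r=1$, and regard $\mu|_{B_{20}(p)}$ as a measure on $\R^3$. We use a small number $\sigma=\sigma(\eta)\leq1/10$ and three absolute constants, $\Lambda,A\gg1$ and $\theta\ll1$. After these are fixed, $\tau_0$ is taken large and $c$ small. Constants $C$ do not depend on $\sigma$, $A$ or $\theta$, while constants $C'$ may. Put
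\[
R=A/\tau\,,\qquad \rho=\theta/\tau\,.
\]
The hypothesis on $\tau$ reads $\sqrt\eps\log\tau\leq c$. So $\eps$ is small, and \eqref{e:persist} holds at all scales between $\rho$ and $1/10$. In particular $\mu(D_s(x))\leq C\eps s$ for all $x\in D_5$ and $s\geq\rho$.

With $\langle z\rangle=(R^2+|z|^2)^{1/2}$, define on $D_5$
\[
w(x)=\sqrt\eps+\int\frac{d\mu(y)}{\langle x-y\rangle^2}\,,\qquad \bar a=a*\Xi_R\,.
\]
Convolutions are taken with respect to Lebesgue measure, which is $J\m\leq C\m$. We have $w\leq\sqrt\eps+C\eps/R$ and $|\partial w|\leq Cw/R$. Lemma \ref{l:osc} and \eqref{e:persist} give
\begin{equation}\label{e:abar}
|\bar a-I|\leq C\sqrt\eps\,,\qquad |\partial\bar a|+R|\partial^2\bar a|\leq Cw\,,\qquad \fint_{B_{2R}(x)}|a-\bar a(x)|\leq CRw(x)\,.
\end{equation}
Let $g$ be the smooth metric on $D_5$ with $g^{ij}=\bar a^{ij}$.

Next put $\ell(z)=1+\log(\langle z\rangle/R)$ and
\[
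\chi(x)=\frac12\int\ell(x-y)^2\,d\mu(y)\,.
\]
Let $P$ be a $2$-plane, let $z_P$ be the projection of $z$ to $P$, and put $s=|z_P|^2/\langle z\rangle^2\in[0,1]$. Then
\[
\tr_P\partial^2\big(\tfrac12\ell^2\big)=\frac{2\ell(1-s)+s}{\langle z\rangle^2}\geq\frac1{\langle z\rangle^2}\,.
\]
This gives the key inequality
\begin{equation}\label{e:key}
\tr_P\partial^2\chi\geq w-\sqrt\eps\qquad\text{for every $2$-plane }P\,.
\end{equation}

For the upper bounds we use $|\partial^j\ell^2|\leq C\ell\langle z\rangle^{-j}$ for $j=1,2,3$, together with $\ell\leq C\log\tau$ and $\ell\leq\langle z\rangle/R$. Summing over dyadic annuli, we have $\int\langle x-y\rangle^{-1}d\mu\leq C\eps\log\tau$ and $\int\ell^2\langle x-y\rangle^{-2}d\mu\leq C\eps/R$. Therefore
\begin{equation}\label{e:chi}
\begin{gathered}
|\chi|+|\partial\chi|\leq C\eps\log^2\tau\leq Cc^2\,,\qquad |\partial^2\chi|\leq Cw\log\tau\,,\\
|\partial^2\chi|^2+|\partial^3\chi|\leq Cw/R\,.
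\end{gathered}
\end{equation}
The bound on $|\partial^2\chi|^2$ comes from the Cauchy--Schwarz inequality.

On the annulus $\{1/2<|x|<5\}$ we set
\[
\varphi_0=\frac{|x|^{-\sigma}-1}{\sigma}\,,\qquad \varphi=\varphi_0+\Lambda\chi\,,\qquad W=\sigma_0+w\,,\qquad \sigma_0=\frac{\sigma}{500}\,.
\]

\begin{lemma}\label{l:weight}
For suitable $\Lambda$ and $A$, the hypotheses of Lemma \ref{l:carleman} hold for $g$, $\varphi$, $W$ and $\tau$.
\end{lemma}

\begin{proof}
By \eqref{e:chi}, $\varphi$ is as close to $\varphi_0$ in $C^1$ as we wish once $c$ is small. This gives the bounds on $|\nabla\varphi|$. By \eqref{e:abar},
\[
H=\partial^2\varphi_0+\Lambda\partial^2\chi+O(w)\,,
\]
with an implied constant independent of $\Lambda$. The trace of $\partial^2\varphi_0$ on a plane containing $x$ is $\sigma|x|^{-\sigma-2}\geq4\sigma_0$. The vector $\nu$ is close to $-x/|x|$, and a $g$-orthonormal pair $(\nu,e)$ is within $C\sqrt\eps$ of a Euclidean orthonormal pair. So \eqref{e:key} and \eqref{e:chi} give
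\[
H(\nu,\nu)+H(e,e)\geq3\sigma_0+\Lambda\big(w-\sqrt\eps-Cw\sqrt\eps\log\tau\big)-Cw\,.
\]
This is at least $2W$ if $\Lambda$ is large and then $c$ is small.

By \eqref{e:abar}, \eqref{e:chi} and $w\leq C/R$, the left side of \eqref{e:slow} is at most
\[
C(1+w/R)\leq C(\sigma_0^{-1}+\tau/A)W\,.
\]
It remains to take $A$ and $\tau_0$ large.
\end{proof}

\subsection{Proof of Theorem \ref{t:three}}

Put $U=u*\Xi_\rho$ and $u^*(x)=\sup_{D_{1/\tau}(x)}|u|$. Then $|U|+\rho|\partial U|\leq Cu^*$.

\paragraph{The equation for $U$} Fix $x$, and put $\phi=\Xi_\rho(x-\cdot)$ and $\bar J=\sqrt{\det\bar a(x)}$. By \eqref{e:ident} we have $\int u\,a^{ij}\partial_{ij}\phi\,d\m=\int Vu\phi\,d\m$, and hence
\[
\bar a^{ij}(x)\,\partial_{ij}U(x)=\int u\,\big(J\bar a^{ij}(x)-\bar Ja^{ij}\big)\partial_{ij}\phi\,d\m+\bar J\int Vu\phi\,d\m\,.
\]
The expression in parentheses is bounded by $C|a-\bar a(x)|$. By \eqref{e:abar}, the right side is therefore bounded by $C(\rho^{-5}R^4w+1)u^*\leq C'(\tau w+1)u^*$.

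Let $\zeta$ be a cutoff function which is supported in $\{1-2\sigma\leq|x|\leq4-\sigma\}$ and equals $1$ on $\{1-\sigma\leq|x|\leq4-2\sigma\}$. The first order coefficients of $\Delta_g$ are $O(w)$, so
\[
|\Delta_g(\zeta U)|\leq C'\tau(1+w)u^*\,.
\]
Put $\omega=We^{2\tau\varphi}$ and
\begin{gather*}
\cA=\{1-\sigma/2<|x|<4-3\sigma\}\,,\qquad \cK=\{1-3\sigma\leq|x|\leq4-\sigma/2\}\setminus\cA\,,\\
I_\cA=\int_\cA\omega\,(u^*)^2\,dx\,,\qquad I_\cK=\int_\cK\omega\,(u^*)^2\,dx\,.
\end{gather*}
Since $w\leq1+C\eps\tau$, we have $\tau^{-1}(1+w)^2\leq C'(\tau^{-1}+\eps)W$. Lemmas \ref{l:carleman} and \ref{l:weight} now give
\begin{equation}\label{e:absorb1}
\int\omega\,(\zeta U)^2\,dx\leq C'(\tau^{-1}+\eps)(I_\cA+I_\cK)\,.
\end{equation}

\paragraph{Comparison of $u$ and $U$} By \eqref{e:persist} and the gradient estimate in (F3), we have $|u-U|\leq C\theta u^*$. By \eqref{e:persist} and the supremum estimate in (F3), we have $u^*(x)^2\leq C\tau^3\int_{D_{3/\tau}(x)}u^2\,d\m$. Write $d\m=dy+(1-J)\,d\m$, and note that $\int_{D_{3/\tau}(x)}|1-J|\,d\m\leq C\sqrt\eps\,\tau^{-3}$. The supremum of $u^2$ on $D_{3/\tau}(x)$ is at most $C\tau^3\int_{D_{5/\tau}(x)}(u^*)^2dy$. It follows that
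\[
u^*(x)^2\leq C\tau^3\int_{D_{5/\tau}(x)}\Big(U^2+(\theta^2+\sqrt\eps)(u^*)^2\Big)dy\,.
\]
On balls of radius $5/\tau$ the weight $\omega$ varies by at most an absolute factor. Multiplying by $\omega(x)$ and integrating over $\cA$, we get
\begin{equation}\label{e:absorb2}
I_\cA\leq C\int\omega\,(\zeta U)^2\,dx+C(\theta^2+\sqrt\eps)(I_\cA+I_\cK)\,.
\end{equation}
Choose $\theta$ small, and then $\tau_0$ large and $c$ small. Then \eqref{e:absorb1} and \eqref{e:absorb2} give $I_\cA\leq I_\cK$.

\paragraph{Conclusion} We have $\varphi=-\log|x|+O(\sigma)$ and $\sigma_0\leq W\leq\tau$. On the inner component of $\cK$ we have $u^*\leq M(1)$, and on the outer one $u^*\leq M(4)$. We may assume $M(2)>M(1)$. Then $u^*\geq M(2)$ on a ball of radius $1/\tau$ centered in $\{1\leq|x|\leq2\}$. Absorbing powers of $\tau$ into $e^{\sigma\tau}$, we deduce from $I_\cA\leq I_\cK$ that
\[
M(2)\leq\max\big\{e^{(\log2+C\sigma)\tau}M(1),\ e^{-(\log2-C\sigma)\tau}M(4)\big\}\,.
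\]
Take $\sigma$ small in terms of $\eta$, and use $(\log2-C\sigma)\tau$ as the new parameter. After adjusting $c$ and $\tau_0$, this is \eqref{e:three}. \qed

\section{Unique continuation and the critical set}\label{s:ucp}

\subsection{Good Points}

Fix $\alpha\in(0,1/2]$ and $p\in\cR$. After rescaling, there is a map $b:B_{10}(p)\to\R^3$ as in (F5), with $r=1$ and $\eta=\alpha/10$. We restrict $\mu$ to $B_1(p)$, where it is finite. In this section constants may depend on $b$, on $u$, and on the point or geodesic under consideration.

\begin{definition}
A point $x\in B_{1/2}(p)$ is \emph{$\alpha'$-good} if $\sup_{r>0}r^{-1-\alpha'}\mu(B_r(x))<\infty$.
\end{definition}

By the Vitali covering lemma, the points which are not $\alpha'$-good form an $\cH^{1+\alpha'}$-null set.

\begin{lemma}\label{l:good}
If $x$ is $\alpha'$-good with $\alpha'\geq\alpha/2$, then $a_{x,r}$ converges as $r\to0$ to a positive definite matrix $a(x)$, and $\fint_{B_r(x)}|a-a(x)|^2\leq Cr^{\alpha'}$.
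\end{lemma}

\begin{proof}
The convergence and its rate follow by summing the square root of \eqref{e:poincare} over dyadic radii. Suppose $a(x)e=0$ for a unit vector $e$. Then $\fint_{B_r(x)}|\nabla(e\cdot b)|^2\leq Cr^{\alpha'/2}$. By the Poincar\'e inequality and (F3), $e\cdot b$ oscillates by at most $Cr^{1+\alpha'/4}$ on $B_{r/2}(x)$. But by (F5) the image of this ball contains a ball of radius $cr^{1+\alpha/10}$. Since $\alpha/10<\alpha'/4$, this is impossible for small $r$.
\end{proof}

For the rest of this subsection, $x$ is $\alpha$-good and $u$ solves \eqref{eq} near $x$. After an affine change of $b$ we have $b(x)=0$ and $a(x)=I$. Then $b$ is a $Cr^\alpha$-chart at $(x,r)$ for all small $r$. Put $\beta=\alpha/2$ and $M(r)=\sup_{D_r}|u|$, and let $\Delta_0$ be the Euclidean Laplacian. By \eqref{e:ident} and Lemma \ref{l:good},
\begin{equation}\label{e:weak}
\begin{gathered}
\Big|\int u\,\Delta_0\phi\,dy\Big|\leq C\int|u|\big(|a-I||\partial^2\phi|+|\phi|\big)\,d\m\,,\\
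\int_{D_s}\big(|a-I|+s^2\big)\,d\m\leq Cs^{3+\beta}\,.
\end{gathered}
\end{equation}
Moreover, if $|z|\leq r$, $\theta\leq1$ and $\theta^{-3}r^\beta$ is small, then (F5) applies at $z$ at scale $2\theta r$. Thus
\begin{equation}\label{e:incl}
D_{\theta r}(z)\subseteq B_{2\theta r}(z)\,.
\end{equation}
We write $\Gamma(y)=-1/(4\pi|y|)$. We also let $\zeta_r$ be a standard cutoff function which equals $1$ on $D_{r/2}$ and is supported in $D_r$.

\begin{definition}
We call $u$ \emph{flat} at $x$ if there is $\gamma>0$ such that $\sup_{B_r(x)}|u|\leq\exp(-\exp(r^{-\gamma}))$ for all small $r$.
\end{definition}

\begin{lemma}\label{l:flat}
If $u$ vanishes to infinite order at the $\alpha$-good point $x$, then $u$ is flat at $x$.
\end{lemma}

\begin{proof}
We may assume $0<M(r)\leq1$ for small $r$. We first prove that
\begin{equation}\label{e:stretched}
M(r)\leq\exp(-cr^{-\beta/4})\qquad\text{for small }r\,.
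\end{equation}
Put $N=\lfloor r^{-\beta/4}\rfloor$ and $\theta=\theta_0/N$, where $\theta_0$ is a small constant. The number $Q=\sup_{D_r}|u(y)||y|^{-N}$ is finite and is attained at some $z$ with $0<t=|z|\leq r$. We claim that $Q\leq CN^3(8/r)^N$. This is clear if $t\geq r/8$, so let $t<r/8$.

With $P_l$ the Legendre polynomials, put
\[
k(y)=(\Gamma*\Xi_{\theta t})(z-y)+\frac1{4\pi}\sum_{l=0}^{N}\frac{t^l}{|y|^{l+1}}P_l\Big(\frac{z\cdot y}{t|y|}\Big)\,.
\]
Then $\Delta_0k=\Xi_{\theta t}(z-\cdot)$ away from the origin. If $|y|\geq(1+\theta)t$, then $k$ is the tail of the Legendre expansion of $\Gamma(z-y)$. Otherwise we estimate its two terms separately. Since $|P_l|\leq1$, in both cases $|k|\leq C\theta^{-1}|y|^{-1}(t/|y|)^N$. This bound changes by a bounded factor on balls of radius $\theta|y|$, so interior estimates give
\[
|\partial^jk(y)|\leq C\theta^{-3}|y|^{-1-j}(t/|y|)^N\,,\qquad j=0,1,2\,.
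\]
Apply \eqref{e:weak} with $\phi=(\zeta_r-\zeta_s)k$ and let $s\to0$. The terms containing derivatives of $\zeta_s$ tend to zero, because $u$ vanishes to infinite order. Using $|u(y)|\leq Q|y|^N$ and summing over dyadic annuli, we obtain
\[
|u*\Xi_{\theta t}(z)|\leq C\theta^{-3}\big((2t/r)^N+r^\beta Qt^N\big)\,.
\]
On $B_{t/N}(z)$ we have $|u|\leq CQt^N$. So (F3) and \eqref{e:incl} give $|u(z)-u*\Xi_{\theta t}(z)|\leq C\theta_0Qt^N$. Since $|u(z)|=Qt^N$, the claim follows if $\theta_0$ is small and then $r$ is small. The claim gives $M(r/16)\leq CN^32^{-N}$, which proves \eqref{e:stretched}.

Now choose $\eta>0$ with $1+2\eta<2^{\beta/4}$. Put $N_j=\log\big(M(2^{1-j})/M(2^{-j})\big)$. By Theorem \ref{t:three} there are numbers $T_j=\exp(c\,2^{j\beta})$ such that, for large $j$,
\[
\tau_0\leq\tau\leq T_j\ \text{ and }\ N_j<\tau\quad\Longrightarrow\quad N_{j+1}<(1+2\eta)\tau\,.
\]
Also $T_{j+1}\geq2T_j$ for large $j$. If $N_j<T_j$ for one large $j$, induction gives $N_i\leq C(1+2\eta)^i$ for all $i\geq j$. This contradicts \eqref{e:stretched}. Hence $N_j\geq T_j$, and so $M(2^{-j})\leq e^{-T_j}$, for all large $j$.
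\end{proof}

\begin{lemma}\label{l:tangent}
If $u(x)=0$ and $u$ does not vanish to infinite order at the $\alpha$-good point $x$, then $u(y)=P(y)+o(|y|^d)$. Here $P\neq0$ is a homogeneous harmonic polynomial of some degree $d\geq1$.
\end{lemma}

\begin{proof}
Let $r$ be small, $\theta=r^{\beta/4}$ and $z\in D_{r/8}$. Take $\phi=\zeta_r\cdot(\Gamma*\Xi_{\theta r})(z-\cdot)$. Then $\int u\Delta_0\phi\,dy=u*\Xi_{\theta r}(z)-h_r(z)$, where $h_r$ collects the terms with derivatives of $\zeta_r$ and is harmonic in $z$. By \eqref{e:weak}, \eqref{e:incl} and (F3),
\[
\sup_{D_{r/8}}|u-h_r|\leq C(\theta^{-3}r^\beta+\theta)M(r)\leq Cr^{\beta/4}M(r)\,.
\]
Let $\gamma_0=\sup\{\gamma:M(r)=O(r^\gamma)\}$, which is finite. The right side is $O(r^\gamma)$ for some noninteger $\gamma>\gamma_0$. By the Cauchy estimates for $h_r-h_{r/2}$, the Taylor polynomials of $h_{2^{-j}}$ of degree $\lfloor\gamma\rfloor$ converge to a harmonic polynomial $\tilde P$, and $u=\tilde P+O(|y|^\gamma)$. Since $\gamma>\gamma_0$, we have $\tilde P\neq0$. Let $P$ be its lowest order part.
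\end{proof}

\subsection{Propagation along Geodesics}

\begin{proposition}\label{p:prop}
Let $x\in B_{1/4}(p)$ be $\alpha$-good, and let $u$ solve \eqref{eq} on $B_s(x)$, where $s\leq1/4$. If $u$ vanishes to infinite order at $x$, then $u=0$ on $B_s(x)$.
\end{proposition}

\begin{proof}
\emph{Step 1. Choice of a geodesic.} On $B_{1/2}(p)$ put
\[
F(y)=\sup_{r>0}\big(r^{-3}\mu(B_r(y))\big)^{1/2}\,.
\]
By \eqref{e:mu}, $F$ has a positive lower bound. Define $q\in(1,2)$ by $1/q=1-\alpha/4$. For $y\in B_r(x)$, radii larger than $r$ contribute at most $Cr^{\alpha/2-1}$ to $F(y)$, while smaller radii see only $\mu|_{B_{2r}(x)}$. Since $q<2$, the weak type inequality for the maximal function gives $\fint_{B_r(x)}F^q\leq Cr^{(\alpha/2-1)q}$. As $(1-\alpha/2)q<1$, it follows from (F2) that
\[
\int_{B_s(x)}\int_0^1F(\gamma_y(t))^q\,dt\,d\m(y)\leq C\int_{B_s(x)}\frac{F(z)^q}{d(x,z)^2}\,d\m(z)<\infty\,.
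\]
So for almost every $y\in B_s(x)$, the unit speed geodesic $\gamma:[0,l]\to X$ from $x$ to $y$ has $f=F\circ\gamma\in L^q$. It suffices to prove $u(y)=0$ for such $y$. We normalize $u$ so that $|u|\leq1$ near $\gamma$.

\emph{Step 2. Charts along the geodesic.} Extend $f$ by zero and put $e(t,r)=\int_{t-r}^{t+r}f$. By H\"older's inequality, $e(t,r)\leq Cr^{\alpha/4}$. For $t\in[0,l]$ and $r\leq l$ there is $t'\in[0,l]$ with $|t'-t|\leq r$ and $f(t')\leq e(t,r)/r$. Hence
\begin{equation}\label{e:along}
\mu(B_{200r}(\gamma(t)))\leq\mu(B_{201r}(\gamma(t')))\leq Ce(t,r)^2r\,.
\end{equation}
In particular, all points of $\gamma$ are $\alpha/2$-good, with a uniform constant. The convergence in Lemma \ref{l:good} is then uniform along $\gamma$. So $a(\gamma(t))$ is continuous in $t$, and is therefore uniformly positive definite.

By \eqref{e:mu}, \eqref{e:poincare} and \eqref{e:along}, for small $r$ the map $(a_{\gamma(t),200r})^{-1/2}(b-b(\gamma(t)))$ is a $Ce(t,r)^2$-chart at $(\gamma(t),r)$. Apply Theorem \ref{t:three} with $\eta=1$, and compare balls by (F5). We obtain $c_1>0$ such that, whenever $r$ is small, $e(t,r)\leq\delta$ and $\tau_0\leq\tau\leq e^{c_1/\delta}$,
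\begin{equation}\label{e:step}
\sup_{B_{1.1r}(\gamma(t))}|u|\leq e^{-3\tau}\quad\Longrightarrow\quad\sup_{B_{1.8r}(\gamma(t))}|u|\leq e^{-\tau}\,.
\end{equation}

\emph{Step 3. The chain of balls.} The one dimensional maximal function $f^*$ of $f$ belongs to $L^q$. So we can divide $[0,l]$ into finitely many intervals $[t_-,t_+]$ on which $\int f^*\leq c_1/100$. By Lemma \ref{l:flat}, $u$ is flat at $\gamma(0)$. It remains to show that flatness at $\gamma(t_-)$ implies flatness at $\gamma(t_+)$.

For small $\delta>0$, let $r_\delta(t)$ be the least $r$ with $e(t,r)=\delta$. This function is $1$-Lipschitz on $[0,l]$ and satisfies
\[
c\delta^{4/\alpha}\leq r_\delta\leq C\delta\,,\qquad 1/r_\delta\leq2f^*/\delta\,.
\]
By flatness there is $k>4/\alpha$ such that $|u|\leq\exp(-e^{c_1/\delta})$ on $B_{2\delta^k}(\gamma(t_-))$ for all small $\delta$. On $[t_-,t_+]$ put
\[
r(t)=\min\{r_\delta(t),\ \delta^k+t-t_-\}\,.
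\]
This is $1$-Lipschitz, and $r(t)\geq r(t_-)=\delta^k$. Define $t_0=t_-$ and $t_{i+1}=\min\{t_i+r(t_i)/4,\,t_+\}$. Then $B_{1.1r(t_{i+1})}(\gamma(t_{i+1}))\subseteq B_{1.8r(t_i)}(\gamma(t_i))$. For small $\delta$, the number of steps needed to reach $t_+$ is at most
\[
1+5\int_{t_-}^{t_+}\frac{dt}{r(t)}\leq1+\frac{c_1}{10\delta}+5\log(1+\delta^{-k})\leq\frac{c_1}{5\delta}\,.
\]
At step $i$ we apply \eqref{e:step} with $\tau=3^{-i-1}e^{c_1/\delta}$. All these values are at least $e^{c_1/(2\delta)}\geq\tau_0$. We conclude that $|u|\leq\exp(-e^{c_1/(2\delta)})$ on $B_{\delta^k}(\gamma(t_+))$ for all small $\delta$. So $u$ is flat at $\gamma(t_+)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ucp}]
For each $\alpha=1/k$ with $k\geq2$, choose countably many charts as above whose rescaled balls $B_{1/4}(p)$ cover $\cR$. Let $E_\alpha$ be the set of regular points which are not $\alpha$-good points of any of these balls. Then $\cH^{1+\alpha}(E_\alpha)=0$, so $E=\bigcap_kE_{1/k}$ has dimension at most one.

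Suppose $u$ vanishes to infinite order at a point of $(\Omega\cap\cR)\setminus E$. By Proposition \ref{p:prop}, the interior $Z$ of $u^{-1}(0)$ is nonempty. If $p\in\overline Z\cap\Omega\cap\cR$, take a chart at $p$ whose domain lies in $\Omega$. Good points have full measure, so there is one in $Z\cap B_{1/8}(p)$, and Proposition \ref{p:prop} gives $p\in Z$. Hence any curve in $\Omega\cap\cR$ which meets $Z$ is contained in $Z$.

By (F1) and the continuity of $u$, it follows that $B_{s/2}(x)\subseteq Z$ whenever $x\in Z$ and $B_s(x)\subseteq\Omega$. Thus $Z$ is closed in $\Omega$, and $Z=\Omega$.
\end{proof}

\subsection{The Dimension of the Critical Set}\label{ss:crit}

\begin{proof}[Proof of Theorem \ref{t:crit}]
Fix $\alpha$ and one of the charts above. For part (1) we consider the $\alpha$-good zeros of $u$ in $B_{1/4}(p)\cap\cR$. For part (2) we consider all the $\alpha$-good points of $B_{1/4}(p)\cap\cR\cap\Omega$. At such a point $x$, the function $u-u(x)$ is a nonzero solution of \eqref{eq}. By Theorem \ref{t:ucp} and Lemma \ref{l:tangent}, it has a leading polynomial $P_x$ of some degree $d\geq1$. If $x\in\cC(u)$, then $d\geq2$.

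Let $S_{d,k}$ be the set of these points at which the degree is $d$ and $\sup_{B_r(x)}|u-u(x)|\leq kr^d$ for $r\leq1/k$. Let $x_i\to x$ in $S_{d,k}$ with $x_i\neq x$. In the coordinates normalized at $x$, suppose that $x_i/|x_i|\to e$. Blowing up at the scales $|x_i|$ and using (F5), we obtain
\[
|P_x(y)-P_x(e)|\leq k|y-e|^d\qquad\text{for all }y\in\R^3\,.
\]
If $d\geq2$, this forces $\partial_eP_x=0$. A harmonic polynomial of degree $d\geq2$ depends on at least two variables, so $e$ lies on a line determined by $x$. If $d=1$ and $u(x_i)=u(x)=0$, then $P_x(e)=0$, so $e$ lies in a plane determined by $x$.

A subset of $\R^3$ whose tangent cone at each of its points lies in an $m$-plane is covered by countably many $m$-dimensional Lipschitz graphs. By the H\"older bound in (F5), we get $\dim S_{d,k}\leq1+\alpha$ for $d\geq2$, and in part (1) also $\dim S_{1,k}\leq2+\alpha$. The remaining regular points lie in $E_\alpha$. Letting $\alpha\to0$ and using (F1) completes the proof.
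\end{proof}

\begin{proof}[Proof of Corollary \ref{c:smooth}]
Otherwise there are counterexamples $(M_i,p_i,u_i)$ with $\delta_i\to0$ and $u_i(p_i)=0$. A subsequence of the $M_i$ converges to a noncollapsed limit $(X,p)$. By \cite{AH}, we may assume that the $u_i$ converge to a harmonic function $u$ on $B_2(p)$, and that $|\nabla u_i|\to|\nabla u|$ strongly in $L^2_{loc}$. So $u$ is nonconstant, and $|\nabla u|=0$ on a set of measure at least $\eta$. Almost everywhere, $|\nabla u|$ equals the pointwise Lipschitz constant of $u$ \cite{Ch}. Hence $\cC(u)$ has positive measure, which contradicts Theorem \ref{t:crit}.
\end{proof}

\section{Dimension four}\label{s:four}

By taking products with circles, it suffices to prove Theorem \ref{t:counter} for $n=4$. We write $x=(t,z)$ with $z=(z_1,z_2,z_3)$. We will find a metric and a function $\Psi$, with $\Psi\to-\infty$ as $t\downarrow0$, such that at each point the Hessian of $\Psi$ has positive trace on \emph{some} $2$-plane containing $\nabla\Psi$. We then construct a harmonic function of size $e^\Psi$.

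\subsection{The Linear Model}

The linearization of the Ricci tensor at the flat metric is
\[
\Ric'(h)_{ij}=\tfrac12\big(\partial_{ki}h_{kj}+\partial_{kj}h_{ki}-\partial_{kk}h_{ij}-\partial_{ij}h_{kk}\big)\,.
\]

\begin{proposition}\label{p:pattern}
There are constants $\theta\in(0,1)$, $C_*$ and $C$ with the following property. Let $J\geq1$ be an integer and $\eps=C_*\theta^{J/5}$. Then there are a smooth function $\chi(z)$, a smooth symmetric $2$-tensor $h(t,z)$ on $\R^4$, and functions $S(z)\geq1$ and $B(z)>0$, all $2\Z^3$-periodic in $z$, such that:
\begin{enumerate}
\item $h(\partial_t,\partial_{z_i})=0$ and $\partial_th(\partial_t,\partial_t)=0$. The restriction of $\partial^2\chi+\frac12\partial_th$ to the $z$-directions has an eigenvalue $\geq S/2$.
\item $|\chi|+|\partial\chi|\leq C$ and $|\partial^2\chi|+|\partial h|\leq CS$.
\item $\Ric'(h)\geq B-2\eps$, $\ |\partial^2h|\leq CB$, $\ |\partial h|^2\leq C\eps B$ and $|h|\leq C\eps$.
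\item $|\partial^m\chi|+|\partial^mh|\leq C_m\theta^{-3mJ}$ for all $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta$ be a small absolute constant, and put $q_1=\theta^{-9/5}$ and $q_2=\theta^{-11/5}$. Write $Q(c,r)=c+[-r,r]^3$, and index the coordinate vectors $e_i$ modulo $3$.

\emph{The Cantor set.} Put $Z=5\theta\Z\cap[-\frac14,\frac14]$ and
\[
\Lambda_0=2\Z^3\,,\qquad \Lambda_{k+1}=\Lambda_k+\theta^kZe_{k+1}\,,\qquad U_k=\bigcup_{c\in\Lambda_k}Q(c,\theta^k)\,.
\]
Thus the children of a cube are arranged along a segment, whose direction changes with each generation. We have $U_0=\R^3$. For $k\geq1$ the doubled cubes $Q(c,2\theta^k)$, $c\in\Lambda_k$, are disjoint and lie in $U_{k-1}$. Each $U_k$ is a product $U_k^1\times U_k^2\times U_k^3$.

\emph{The curvature.} Let $\alpha=1/10$, $s=(\theta^2+z_1^2+z_2^2)^{1/2}$ and $f=s^\alpha$. Then $\Delta f\geq\alpha^2s^{\alpha-2}$ and $\partial^2f\geq-\alpha s^{\alpha-2}$. For
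\[
\hat h=-2f\big(dt^2+dz_3^2+21(dz_1^2+dz_2^2)\big)
\]
we compute
\[
\Ric'(\hat h)=\Delta f\,\big(dt^2+dz_3^2+21(dz_1^2+dz_2^2)\big)+2\partial^2f\geq\alpha^2s^{\alpha-2}\,.
\]
Let $\zeta(z)$ be a fixed cutoff function which is supported in the interior of $Q(0,1)$ and equals $1$ on $Q(0,\frac12)$. With constants independent of $\theta$,
\[
\Ric'(\zeta^2\hat h)\geq\alpha^2\zeta^2s^{\alpha-2}-C\zeta s^{\alpha-1}-C\geq\tfrac12\alpha^2\zeta^2s^{\alpha-2}-C\,.
\]
Multiply by a small constant and permute the coordinates. Since $\theta^{\alpha-2}\gg q_1$, we obtain tensors $H_i(z)$ supported in the interior of $Q(0,1)$ such that $\Ric'(H_i)\geq-1$ everywhere, and $\Ric'(H_i)\geq2q_1$ on the cubes $Q(c,\theta)$, $c\in Ze_i$. Put
\[
h^0=\sum_{k=0}^{3J-1}(q_1\theta^2)^k\sum_{c\in\Lambda_k}H_{k+1}\Big(\frac{z-c}{\theta^k}\Big)\,.
\]
Let $k=k(z)\leq3J$ be the largest index with $z\in U_k$. If $k\geq1$, the generations before $k$ contribute at least $2q_1^k$ to $\Ric'(h^0)$, generation $k$ contributes at least $-q_1^k$, and the later ones vanish. So $\Ric'(h^0)\geq q_1^k$ if $k\geq1$, and $\Ric'(h^0)\geq-1$ if $k=0$. Since $q_1\theta^2<1<q_1\theta$, we also have
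\begin{equation}\label{e:h0}
|h^0|\leq C\,,\qquad|\partial h^0|\leq C(q_1\theta)^k\,,\qquad|\partial^2h^0|\leq Cq_1^k\,,
\end{equation}
where from now on $C$ may depend on $\theta$.

\emph{The oscillation.} With $r=\theta^{3J}$, put
\[
h^1=c_2\,q_1^{3J}r^2\sum_{c\in\Lambda_{3J}}\zeta\Big(\frac{z-c}{2r}\Big)\Big(2\sin\frac tr\,dz_1dz_2-2\cos\frac tr\,dz_1dz_3\Big)\,.
\]
This tensor is supported in $U_{3J-1}$ and satisfies \eqref{e:h0}. If $c_2=c_2(\theta)$ is small, then $|\Ric'(h^1)|\leq\frac12q_1^{3J-1}$. The matrix $\partial_th^1$ has zero diagonal, and on $U_{3J}$ its largest eigenvalue is $c_2(q_1\theta)^{3J}$ for every $t$.

Set $\eps=2c_2^{-1}\theta^{J/5}$, $h=\eps(h^0+h^1)$ and $B=\frac12\eps q_1^{k(z)}$. Then (3) holds. Put $j=\lfloor k(z)/3\rfloor$ and $S=q_2^j$. Since $(q_1\theta)^3=\theta^{-1/5}q_2$, we have $|\partial h|\leq CS$, and on $U_{3J}$ the largest eigenvalue of $\frac12\partial_th$ is $q_2^J$.

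\emph{The function $\chi$.} The third generation descendants of $Q(0,1)$ fill $K_1\times K_2\times K_3$, where
\[
K_i=\theta^{i-1}Z+[-\theta^3,\theta^3]\subset[-\tfrac13,\tfrac13]\,.
\]
Each $K_i$ consists of about $1/(10\theta)$ disjoint intervals of length $2\theta^3$. So it supports a smooth probability density $\nu_i\leq100\,\theta^{-2}$.

Fix an even Lipschitz function $p\geq0$ which is supported in $[-\frac32,\frac32]$, is smooth and convex on $[0,\infty)$, and has $p\geq1$ and $p''\geq1$ on $(0,\frac43]$. Put $P(z)=\prod_i(p*\nu_i)(z_i)$. Then $P$ is supported in $Q(0,2)$, and $|\partial^2P|\leq C_1\theta^{-2}$ with $C_1$ independent of $\theta$. If $z_i\notin K_i$, then $\partial_{ii}P(z)\geq0$. If in addition $z\in Q(0,1)$, then $\partial_{ii}P(z)\geq1$. Define
\[
\chi=\sum_{l=0}^{J-1}(q_2\theta^6)^l\sum_{c\in\Lambda_{3l}}P\Big(\frac{z-c}{\theta^{3l}}\Big)\,.
\]

At the point $z$, the levels $l\geq j+2$ vanish. Since $q_2\theta^3<1$, this gives (2). The levels $l<j$ contribute at most $27C_1\theta^{-2}\sum_{l<j}q_2^l\leq S/2$ to $|\partial^2\chi|$, because $\theta$ is small. If $j=J$, there are no other levels, and (1) follows from the eigenvalue of $\frac12\partial_th$.

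If $j<J$, then $z\in U_{3j}$ and $z_i\notin U^i_{3j+3}$ for some $i$. Every term of level $l\geq j$ then has $\partial_{ii}\geq0$, and one term of level $j$ has $\partial_{ii}\geq S$. So $\partial_{ii}\chi\geq S/2$. As $\partial_th$ has zero diagonal, (1) follows again. Property (4) is clear from the formulas.
\end{proof}

\subsection{The Metric and the Function $\Psi$}

Put $s=1/t$. Fix a smooth function $\omega$ with $\omega(s+1)=\omega(s)+1$, and with $\omega'=-1$ outside $[\frac13,\frac23]+\Z$. Fix a $1$-periodic function $\xi(s)\in[0,1]$ which is the square of a smooth function, equals $1$ on $[\frac13,\frac23]$, and vanishes outside $[\frac14,\frac34]+\Z$. Given a small $t_0$ and a large $\tau_*$, define for $0<t\leq t_0$
\[
\tau(t)=\tau_*e^{\omega(1/t)}\,,\qquad \Phi(t)=-\int_t^{t_0}\tau\,.
\]
For each large integer $j$, apply Proposition \ref{p:pattern} with the least $J$ for which $\eps\leq j^{-10}$. Thus $J=O(\log j)$. On the layer $j\leq s\leq j+1$ of $(0,t_0]\times\T^3$ put
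\begin{equation}
g=g_0+j^{-3}\xi\,h(j^6x)\,,\qquad \Psi=\Phi+j^{-9}\tau\xi\,\chi(j^6z)\,,
\end{equation}
where $h(j^6x)$ is the matrix of $h$ evaluated at $j^6x$. Both are smooth on $(0,t_0]\times\T^3$. By property (4),
\begin{equation}\label{e:tame}
|\partial^mg|+\tau^{-1}|\partial^m\Psi|\leq C_mt^{-C_m}\,,\qquad m\geq1\,,
\end{equation}
with constants independent of $\tau_*$.

\begin{lemma}\label{l:envelope}
If $t_0$ is small, then $|g-g_0|\leq Ct^3$, $\Ric_g\geq-Ct$ and $d\Psi=\tau(dt+O(t^3))$. Moreover, with $\nu=\nabla\Psi/|\nabla\Psi|$, at each point there is a unit vector $e\perp\nu$ such that
\begin{equation}\label{e:strict}
\nabla^2\Psi(\nu,\nu)+\nabla^2\Psi(e,e)\geq\tau\,.
\end{equation}
\end{lemma}

\begin{proof}
On the $j$-th layer we have $|\partial\xi|\leq Cj^2\sqrt\xi$ and $|\partial^2\xi|\leq Cj^4$. The bounds on $g-g_0$ and $d\Psi$ follow from (2) and (3). For $k=g-g_0$, property (3) and $2\sqrt{\xi\eps B}\leq\xi B+\eps$ give
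\[
\partial^2k=j^9\xi\,\partial^2h+O\big(j^5(\xi B+\eps)\big)\,,\qquad |k||\partial^2k|+|\partial k|^2\leq C(\xi B+\eps)\,.
\]
Since $\Ric_g=\Ric'(k)+O(|k||\partial^2k|+|\partial k|^2)$, we obtain $\Ric_g\geq\frac12j^9\xi B-Cj^9\eps\geq-C/j$.

Next, $\Phi''=-s^2\omega'\tau$ and $\partial g=j^3\xi\,\partial h+O(1)$. Using (1) and (2) to compute the Christoffel term, we find
\[
\tau^{-1}\nabla^2\Psi=-s^2\omega'dt^2+j^3\xi\Big(\partial^2\chi+\tfrac12\partial_th-\sum_i\partial_{z_i}h_{tt}\,dt\,dz_i\Big)+O(\xi S+1)\,.
\]
We have $\nu=\partial_t+O(j^{-3})$, and we can choose $e\perp\nu$ within $O(j^{-3})$ of the unit eigenvector in (1). The left side of \eqref{e:strict} is then at least
\[
\tau\big(-s^2\omega'+\tfrac12j^3\xi S-C\xi S-C\big)\,.
\]
Where $\xi<1$ we have $-s^2\omega'\geq j^2$. Where $\xi=1$, the term $\frac12j^3S$ dominates all the others. In both cases \eqref{e:strict} holds for large $j$.
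\end{proof}

\subsection{The Harmonic Function}

\begin{proposition}\label{p:exact}
If $\tau_*$ is large, there are a smooth metric $\tilde g$ and a smooth function $u$ on $(0,t_0/3)\times\T^3$ such that
\[
\Delta_{\tilde g}u=0\,,\qquad \sum_{m\leq2}|\partial^m(\tilde g-g)|\leq\tau^{-1}\,,\qquad |u|+|\partial u|\leq\tau^Ce^\Psi\,.
\]
Moreover, $\nabla u\neq0$ on $\{\Psi=-i\}$ for all large integers $i$.
\end{proposition}

\begin{proof}
Let $N$ be a large integer, to be fixed at the end. Exponents denoted by $C$ are independent of $N$ and $\tau_*$, and $\tau_*$ is large in terms of $N$. Since $\tau\geq c\tau_*e^{1/t}$, each of the finitely many quantities below which is bounded by $C_Nt^{-C_N}$ is then bounded by $\tau^{1/100}$. We write $|f|_m=\sum_{l\leq m}|\partial^lf|$.

\emph{Step 1. Wave packets.} Fix a point $x_0$ with $t\leq t_0/2$, and put $T=|\nabla\Psi(x_0)|\simeq\tau$. Make a quadratic change of coordinates so that $x_0=0$, $g=I+O(|x|^2)$, $\nu=e_1$ and $e=e_2$. Let $H=T^{-1}\nabla^2\Psi(x_0)$ and $c=\frac12(H_{11}+H_{22})$. By \eqref{e:strict}, $c\geq1/4$.

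The matrix $H'=H-cI$ has $H'_{11}+H'_{22}=0$. So there is a real symmetric matrix $H''$ with $H''e_1=-H'e_2$, $H''e_2=H'e_1$ and $|H''|\leq C|H'|$. With $\zeta=e_1+\mathrm ie_2$, we have $\zeta\cdot\zeta=0$ and $(H'+\mathrm iH'')\zeta=0$.

The operator $\zeta\cdot\partial$ maps homogeneous polynomials of degree $m+1$ onto those of degree $m$. Given $N'$, we can therefore solve degree by degree for polynomials
\[
\phi=\zeta\cdot x+\tfrac12(H'+\mathrm iH'')x\cdot x+\dots
\]
and $A_0,\dots,A_{N'}$ such that, with $A_{-1}=0$,
\[
g(\nabla\phi,\nabla\phi)=O(|x|^{N'})\,,\qquad 2g(\nabla\phi,\nabla A_l)+A_l\Delta_g\phi+\Delta_gA_{l-1}=O(|x|^{N'})\,.
\]
We take $A_l(0)=0$ for $l\geq1$, and we make three choices of $A_0$, beginning with $1$, $x_3$ and $x_4$ respectively. By \eqref{e:tame}, all coefficients and implied constants are bounded by $C_{N'}t^{-C_{N'}}$. Hence
\[
\Psi(x_0)+T\operatorname{Re}\phi\leq\Psi-T|x|^2/10\qquad\text{for }|x|\leq2T^{-1/3}\,.
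\]

Cut off the functions $e^{\Psi(x_0)+T\phi}\sum_lT^{-l}A_l$ between the radii $T^{-1/3}$ and $2T^{-1/3}$. Let $W_1,W_2$ be the real and imaginary parts of the first of them, divided by $T$. Let $W_3,W_4$ be the real parts of the other two. We have $|x|^me^{-T|x|^2/10}\leq C_mT^{-m/2}$, and the cutoff errors are exponentially small. So if $N'$ is large in terms of $N$,
\begin{equation}\label{e:packet}
|W_l|_m\leq\tau^{m+1}e^\Psi\quad(m\leq4)\,,\qquad |\Delta_gW_l|_4\leq\tau^{-N}e^\Psi\,.
\end{equation}
At $x_0$ we have $e^{-\Psi}\nabla W_l=e_l+O(\tau^{-1/2})$. By \eqref{e:packet}, this remains true within distance $\tau^{-4}$ of $x_0$.

\emph{Step 2. A random sum.} Put $\sigma=-\Psi$. Then $(\sigma,z)$ are coordinates, and the derivatives of the coordinate change and of its inverse, up to any fixed order, are bounded by $\tau^C$. We consider only integers $i$ for which $\{\sigma\geq i-2\}\subset\{t<t_0/2\}$. On $\{|\sigma-i|\leq2\}$ the function $\tau$ is comparable to a number $\tau_i$. Since $|\Psi|\leq C\tau$, we have $\tau_i\geq c(\tau_*+i)$. Also $\tau_l\geq c\tau_i$ for $l\geq i$.

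Choose a net in $\{t\leq t_0/2\}$ with local spacing comparable to $\tau^{-5}$. Let $v$ be the sum of all the packets $W_l$ centered at points of the net, with independent coefficients uniformly distributed in $[-1,1]$. At most $\tau^C$ terms are nonzero at any point, so
\begin{equation}\label{e:v}
|v|_4\leq\tau^Ce^\Psi\,,\qquad|\Delta_gv|_4\leq\tau^{C-N}e^\Psi\,.
\end{equation}
Fix a point, and condition on all coefficients except the four at the nearest point of the net. This shows that the event $|\nabla v|\leq2\delta e^\Psi$ at that point has probability at most $C\delta^4$.

The set
\[
K_i=\{\sigma=i\}\cup\{i\leq\sigma\leq i+1,\ z=0\}
\]
is three dimensional, and near it $e^{-\Psi}|\nabla v|$ is $\tau_i^C$-Lipschitz. So to obtain $|\nabla v|\geq\delta e^\Psi$ on $K_i$, it suffices to have $|\nabla v|\geq2\delta e^\Psi$ at $\tau_i^{C}\delta^{-3}$ points. This fails with probability at most $\tau_i^{C_2}\delta$, for some $C_2$ independent of $N$. Take $\delta=\tau_i^{-C_2-2}$. Since $\sum_i\tau_i^{-2}<1$, there is a choice of coefficients which works for all $i$.

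Using the Lipschitz bound once more, we find numbers $\delta_i=\tau_i^{-C}$ such that
\begin{equation}\label{e:lower}
|\nabla v|\geq\tau^{-C}e^\Psi\quad\text{on}\quad\mathcal G=\bigcup_i\Big(\{|\sigma-i|<\delta_i\}\cup\{i\leq\sigma\leq i+1,\ |z|<\delta_i\}\Big)\,.
\end{equation}

\emph{Step 3. Moving the error into $\mathcal G$.} On $\{i<\sigma<i+1\}$, solve $\Delta_gv_i=\Delta_gv$ with zero boundary values. On this layer $e^\Psi\simeq e^{-i}$. The energy estimate, followed by interior and boundary Schauder estimates at scale $\tau_i^{-C}$, gives $|v_i|_5\leq\tau_i^{C-N}e^{-i}$.

Let $\zeta_i(\sigma)$ be a standard cutoff function which is supported in $(i,i+1)$ and equals $1$ on $[i+\delta_i/2,\,i+1-\delta_{i+1}/2]$. Put $u=v-\sum_i\zeta_iv_i$. For large $N$, the function $u$ still satisfies \eqref{e:lower} and the first bound in \eqref{e:v}. Moreover,
\[
\Delta_gu\,dV_g=\sum_if_i\,d\sigma\,dz\,,\qquad \operatorname{supp}f_i\subseteq\{|\sigma-i|\leq\delta_i/2\}\,,\qquad|f_i|_3\leq\tau_i^{C-N}e^{-i}\,.
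\]
Here and below we discard the first few layers, which lie in $\{t>t_0/3\}$.

Put $m_i=\sum_{l\geq i}\int f_l$, so that $|m_i|\leq\tau_i^{C-N}e^{-i}$. Let $\beta_i(z)$ be a standard bump function of integral $1$ supported in $\{|z|<\delta_i\}$. The coordinate divergence of the vector field
\[
-\sum_im_{i+1}\beta_i(z)\zeta_i(\sigma)\,\partial_\sigma
\]
is supported in the slabs $\{|\sigma-i|\leq\delta_i/2\}$. Its integral over the $i$-th slab is $m_i-m_{i+1}=\int f_i$.

After subtracting this divergence, we are left in each slab with a function $f$ of integral zero. Let $\bar f(z)=\int f\,d\sigma$, and let $\varrho(\sigma)$ be a bump function of integral $1$ supported in the slab. Then $f-\varrho\bar f$ is the $\sigma$-derivative of a function supported in the slab, and $\varrho\bar f=\dv_z(\varrho\,\nabla_z\Delta_{\T^3}^{-1}\bar f)$. Adding these fields and dividing by the density of $dV_g$, we obtain a smooth vector field $Y$ with
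\[
\dv_gY=\Delta_gu\,,\qquad\operatorname{supp}Y\subset\mathcal G\,,\qquad|Y|_2\leq\tau^{C-N}e^\Psi\,.
\]

\emph{Step 4. Correcting the metric.} Define the $g$-symmetric endomorphism
\[
A=I-\frac{Y\otimes\nabla u+\nabla u\otimes Y}{|\nabla u|^2}+\frac{\langle Y,\nabla u\rangle}{|\nabla u|^4}\,\nabla u\otimes\nabla u\,,
\]
with $A=I$ outside $\mathcal G$. Then $A\nabla u=\nabla u-Y$, so $\dv_g(A\nabla u)=0$. In dimension four, this says that $u$ is harmonic for
\[
\tilde g=(\det A)^{1/2}g(A^{-1}\cdot,\cdot)\,.
\]
By \eqref{e:lower} and the upper bounds on $u$ and $Y$, we have $|\tilde g-g|_2\leq\tau^{C-N}$. It remains to fix $N$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:counter}]
Choose $t_0$ small in terms of $\eta$, and then $\tau_*$ large. Fix an integer $j_1>3/t_0$. For $j>j_1$, let $\zeta_j(s)$ be supported in $(j_1,j)$ and equal to $1$ on $[j_1+\frac14,j-\frac14]$, with transition profiles independent of $j$. Put
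\[
g_j=g_0+\zeta_j(1/t)(\tilde g-g_0)\,.
\]
This is a smooth metric on $\R\times\T^3$. Since $g=g_0$ wherever $\zeta_j$ is not locally constant, we have $g_j=g+\zeta_j(\tilde g-g)$ for $j_1\leq s\leq j$, and $g_j=g_0$ elsewhere. By Lemma \ref{l:envelope}, Proposition \ref{p:exact} and \eqref{e:tame}, we have $|g_j-g_0|\leq\eta$, and where $g_j\neq g_0$,
\[
\Ric_{g_j}\geq-Ct_0-Ct^{-C}\tau^{-1}\geq-\eta\,.
\]
Since $\tilde g\to g_0$ as $t\downarrow0$, the $g_j$ converge uniformly to a continuous metric $g_\infty$. It equals $g_0$ for $t\leq0$ and $\tilde g$ for $0<t<t_1=1/(j_1+1)$.

For small $t$ we have $\Psi\leq-ct^2\tau$, so $\tau^Ce^\Psi\to0$ as $t\downarrow0$. Hence the extension of $u$ by zero is $C^1$. Its gradient vanishes on $\{t=0\}$, so it is weakly $g_\infty$-harmonic on $\{t<t_1\}$. Finally, $\nabla u\neq0$ on the hypersurfaces $\{\Psi=-i\}$, and these accumulate at every point of $\{t=0\}$.
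\end{proof}

\begin{thebibliography}{FGJW}
\small

\bibitem[AH]{AH} L. Ambrosio and S. Honda, \emph{Local spectral convergence in $RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).

\bibitem[AK]{AK} L. Ambrosio and B. Kirchheim, \emph{Rectifiable sets in metric and Banach spaces}, Math. Ann. 318 (2000).

\bibitem[BM]{BM} M. Biroli and U. Mosco, \emph{A Saint-Venant type principle for Dirichlet forms on discontinuous media}, Ann. Mat. Pura Appl. 169 (1995).

\bibitem[BNS]{BNS} E. Bru\`e, A. Naber and D. Semola, \emph{Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. 228 (2022).

\bibitem[Ch]{Ch} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).

\bibitem[CC]{CC} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

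\bibitem[CJN]{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).

\bibitem[CNV]{CNV} J. Cheeger, A. Naber and D. Valtorta, \emph{Critical sets of elliptic equations}, Comm. Pure Appl. Math. 68 (2015); arXiv:1207.4236.

\bibitem[CN]{CN} T. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).

\bibitem[DPG]{DPG} G. De Philippis and N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem[DSZ]{DSZ} N. Dencker, J. Sj\"ostrand and M. Zworski, \emph{Pseudospectra of semiclassical (pseudo-)differential operators}, Comm. Pure Appl. Math. 57 (2004).

\bibitem[De]{De} Q. Deng, \emph{H\"older continuity of tangent cones in $RCD(K,N)$ spaces and applications to nonbranching}, Geom. Topol. 29 (2025).

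\bibitem[DZ1]{DZ1} Q. Deng and X. Zhao, \emph{Failure of strong unique continuation for harmonic functions on RCD spaces}, arXiv:2204.13889.

\bibitem[DZ2]{DZ2} Q. Deng and X. Zhao, \emph{Unique continuation problem on RCD spaces. I}, arXiv:2212.14237.

\bibitem[FGJW]{FGJW} B. Foster, J. Greilhuber, X. Jiang and Z. Wang, \emph{Sharp upper bounds for critical sets of harmonic functions}, arXiv:2612.11442.

\bibitem[GL]{GL} N. Garofalo and F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. 35 (1986).

\bibitem[Gi]{Gi} N. Gigli, \emph{Nonsmooth differential geometry: an approach tailored for spaces with Ricci curvature bounded from below}, Mem. Amer. Math. Soc. 251 (2018).

\bibitem[GRS]{GRS} N. Gigli, T. Rajala and K.-T. Sturm, \emph{Optimal maps and exponentiation on finite-dimensional spaces with Ricci curvature bounded from below}, J. Geom. Anal. 26 (2016).

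\bibitem[Han]{Han} Q. Han, \emph{Singular sets of solutions to elliptic equations}, Indiana Univ. Math. J. 43 (1994).

\bibitem[HL]{HL} F. R. Harvey and H. B. Lawson, \emph{$p$-convexity, $p$-plurisubharmonicity and the Levi problem}, Indiana Univ. Math. J. 62 (2013).

\bibitem[HoL]{HoL} S. Honda and J. Lu, \emph{Gel'fand's inverse problem under Ricci curvature bounds}, arXiv:2602.14527.

\bibitem[HP]{HP} S. Honda and Y. Peng, \emph{A note on the topological stability theorem from RCD spaces to Riemannian manifolds}, Manuscripta Math. 172 (2023).

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{Linear partial differential operators}, Springer, 1963.

\bibitem[HJ]{HJ} Y. Huang and W. Jiang, \emph{Volume estimates for singular sets and critical sets of elliptic equations with H\"older coefficients}, arXiv:2309.08089.

\bibitem[Ji]{Ji} R. Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).

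\bibitem[KM]{KM} V. Kapovitch and A. Mondino, \emph{On the topology and the boundary of $N$-dimensional $RCD(K,N)$ spaces}, Geom. Topol. 25 (2021).

\bibitem[KT]{KT} H. Koch and D. Tataru, \emph{Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients}, Comm. Pure Appl. Math. 54 (2001).

\bibitem[Mi]{Mi} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974).

\bibitem[NV]{NV} A. Naber and D. Valtorta, \emph{Volume estimates on the critical sets of solutions to elliptic PDEs}, Comm. Pure Appl. Math. 70 (2017).

\bibitem[OAI]{OAI} OpenAI, \emph{Smooth counterexamples to Yau's nodal upper bound in dimensions three and four}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Pl]{Pl} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. 11 (1963).

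\bibitem[Sa]{Sa} E. Sawyer, \emph{Unique continuation for Schr\"odinger operators in dimension three or less}, Ann. Inst. Fourier 34 (1984).

\bibitem[Vi]{Vi} I. Y. Violo, \emph{An overview of regularity results for the Laplacian and $p$-Laplacian in metric spaces}, arXiv:2502.00825.

\bibitem[Wo]{Wo} T. Wolff, \emph{A property of measures in $\R^N$ and an application to unique continuation}, Geom. Funct. Anal. 2 (1992).

\end{thebibliography}

\end{document}
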